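# Reachability is undecidable for one-dimensional piecewise affine maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a deterministic piecewise affine map of the unit interval, with finitely many pieces and rational coefficients, whose point-to-point reachability problem is undecidable. This answers a question left open by Koiran, Cosnard and Garzon in 1994. It follows that reachability is undecidable for rectangular hybrid automata with two variables and positive rates. Time-bounded reachability is undecidable with three variables when rates of both signs are allowed.

## 1. Introduction

A central aim of the theory of hybrid automata is to find where reachability becomes undecidable [9]. Brihaye, Doyen, Geeraerts, Ouaknine, Raskin and Worrell [6] studied this over bounded time. For rectangular automata they proved decidability when all rates are non-negative, and undecidability when rates have both signs. The decidable case was later shown to be NEXPTIME-complete [7].

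The boundary in terms of the *number of variables* has remained unknown, because two-variable automata can iterate the following maps.

A *piecewise affine map* (PAM) is a function $F:[0,1)\to[0,1)$ given by a finite partition into half-open intervals with rational endpoints, and a formula $F(\xi)=a\xi+b$ with $a,b\in\mathbb Q$ on each interval. The *reachability problem* asks, given $F$ and rationals $\xi,\zeta$, whether $F^m(\xi)=\zeta$ for some $m\ge0$.

### Previous results

- Koiran, Cosnard and Garzon [10] proved undecidability for two-dimensional piecewise affine maps and left dimension one open.
- Asarin, Maler and Pnueli [1] proved undecidability for three-dimensional piecewise constant derivative systems. Asarin and Schneider [3], later with Mysore and Pnueli [2], showed that several planar hybrid models are at least as hard as PAMs.
- Reachability is decidable for two-piece PAMs whose branches are both onto (Bournez, Kurganskyy and Potapov [5]), and for injective two-piece PAMs (Ghahremani, Kelmendi and Ouaknine [8]).
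- In dimension one, undecidability was known for richer models. One is piecewise rational maps of degree two [11]. Another is nondeterministic iteration of Möbius maps, which underlies the recent proof by Quartz, Shevchenko, De Sterck and Liu [14] that $2\times2$ matrix mortality is undecidable. That proof uses non-affine maps and nondeterministic guesses, and a PAM has neither.

### New results

**Theorem 1.** There are a fixed PAM $F$ with positive slopes, a fixed rational $\zeta$, and a computable sequence of rationals $(\xi_\rho)_{\rho\in\mathbb N}$ such that it is undecidable, given $\rho$, whether the orbit of $\xi_\rho$ contains $\zeta$. The same holds with $\zeta$ replaced by a fixed open interval.

These orbits never meet an endpoint of a piece, so endpoint conventions do not matter.

A hybrid automaton is *singular* if each variable has a single rate in each location. It is *rectangular* if its constraints compare individual variables with constants [6].

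**Corollary 2.** For singular rectangular hybrid automata:

1. Reachability is undecidable with two variables, even if one is a clock, all rates are positive, and all resets are to zero.
2. Time-bounded reachability is undecidable with three variables, even without resets.

Part 1 is optimal: with one variable, the constants cut the line into the classes of a finite time-abstract bisimulation. Theorem 1 also gives undecidability for the models to which PAM reachability has been reduced, such as planar hierarchical piecewise constant derivative systems [2, 3].

### The main step

A *partial map* $G$ consists of finitely many disjoint open intervals with rational endpoints, each carrying an increasing rational affine map. Write $\xi\leadsto\zeta$ if $G^m(\xi)$ is defined and equals $\zeta$ for some $m\ge0$.

**Theorem 3.** There is $\alpha\in(0,1)$, the sixth power of a rational, with the following property. For every integer $h\ge1$ there are a rational $H>0$, a partial map $G$ with domain in $(0,H)$, and non-constant rational affine maps $\mathrm{in}$ and $\mathrm{out}$ such that
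$$\mathrm{in}(\alpha^n)\leadsto \mathrm{out}(\alpha^{hn/6})>H\qquad\text{for all }n\ge1 .$$

So finitely many affine pieces can multiply an *exponent* by $2$, $3$, $\frac12$ or $\frac13$.

To prove this, we build an eight-piece map that reproduces itself at a smaller scale (Section 3). Copies of it at all scales form a map with infinitely many pieces, which is simulated by finitely many of them (Section 4). The self-similarity equations are solved for two scaling ratios at once, $\lambda$ and $-\lambda/2$ (Section 2). The first ratio governs the order of the points. The second contributes a tiny perturbation, which carries the output (Section 5).

The eight-piece map is modelled on renormalization fixed points of Lorenz maps (see [15]). Belk, Hyde and Moore [4] showed that a rational piecewise linear circle map can be periodic under renormalization, which suggested looking for such a map. The only outside results used in the proofs are the theorems of Minsky and Zsigmondy stated in Section 6.

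## 2. Parameters

We compute in the ring $R=\mathbb R\times\mathbb R$ with coordinatewise operations, and write $x=(x',x'')$. A real number $a$ is identified with $(a,a)$.

Write $x\prec y$ if $x'<y'$. Write $x\preceq y$ if $x\prec y$ or $x=y$, where equality is in *both* coordinates. Both relations are transitive, and both are preserved by $x\mapsto ax+b$ when $a\succ0$.

For a rational $\lambda>0$, an integer $r\ge1$ and an even integer $e\ge2$, put
$$\beta=\tfrac78,\qquad \alpha=\beta^{6r},\qquad z=(\lambda,-\lambda/2),\qquad s=(\tfrac72,\tfrac78),$$
$$(e_1,\dots,e_7)=(5,2,e,1,e,1,1).$$
Note that $s=Sz^2$ for the positive rational $S=7/(2\lambda^2)$.

**Lemma 4.** One can fix $\lambda<1/49$ and $r$ so that the following holds for every even $e\ge2$. There are positive rationals $p_1,\dots,p_7$ such that $X_j=p_jz^{e_j}$ and $t_j=X_j/(1-X_j)$ satisfy
$$0\prec X_j\prec1,\qquad X_1=zs^2,\qquad X_7=z,\qquad X_3'=\alpha,$$
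$$\sum_{j=1}^6t_j(1+t_{j+1})+(z+s^{-1})(1+t_1)(1+t_7)=1,\tag{1}$$
$$\Big(\frac{t_1}{s-1}+t_1(1+t_2)+t_2(1+t_3)\Big)''\ne1.\tag{2}$$

*Proof.* Take $p_1=S^2$, $p_7=1$ and $p_3=p_5=\alpha\lambda^{-e}$. Then $X_3=X_5=(\alpha,2^{-e}\alpha)$. As $\lambda\to0$ and $r\to\infty$, the elements $t_1,t_3,t_5,t_7$ tend to $0$, uniformly in $e$.

Choosing $p_2,p_4,p_6$ amounts to choosing positive rationals $u,v,w$ as the first coordinates of $t_2,t_4,t_6$. Since $X_j''=(-\frac12)^{e_j}X_j'$, we then have
$$t_2=\Big(u,\frac{u}{4+3u}\Big),\qquad t_4=\Big(v,\frac{-v}{2+3v}\Big),\qquad t_6=\Big(w,\frac{-w}{2+3w}\Big).$$
Equation (1) reads $At_2+Bt_4+Ct_6=D$, where
$$A=1+t_1+t_3,\qquad B=1+t_3+t_5,\qquad C=1+t_5+t_7,$$
$$D=1-t_1-t_3-t_5-(z+s^{-1})(1+t_1)(1+t_7).$$
Its second coordinate can be written as
$$\frac{A''-B''}{3}-\frac23\Big(\frac{2A''}{4+3u}-\frac{B''}{2+3v}\Big)-\frac{C''w}{2+3w}=D''.$$
Hence (1) follows from three *linear* equations in $u,v,w$ with rational coefficients:
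$$A'u+B'v+C'w=D',$$
$$B''(4+3u)=2A''(2+3v),$$
$$C''w=(2+3w)\Big(\frac{A''-B''}3-D''\Big).$$

In the limit, $A,B,C\to1$ and $D\to(\frac57,-\frac17)$. The system becomes
$$u+v+w=\tfrac57,\qquad u=2v,\qquad 7w=2+3w.$$
This is nonsingular, with positive solution $(u,v,w)=(\frac17,\frac1{14},\frac12)$. At this solution the left side of (2) has limit $\frac1{31}$.

By continuity, if $\lambda$ is small and $r$ is large, then for every $e$ the system has a unique solution. That solution is rational and positive, and it satisfies (2). ∎

Fix $\lambda$ and $r$, and hence $\alpha$, for the rest of the paper. In Sections 3–5 we also fix an even $e\ge2$ and the corresponding $p_j$. The elements $z$, $s$, $s-1$, $X_j$ and $1-X_j$ are invertible in $R$. We often use
$$1+t_j=(1-X_j)^{-1},\qquad X_j(1+t_j)=t_j .$$

## 3. A self-similar map with eight pieces

Define points of $R$ by
$$c_8=0,\qquad c_7=t_7,\qquad c_j=c_{j+1}+t_j(1+t_{j+1})\quad(1\le j\le6),$$
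$$c_0=c_1+\frac{t_1(z+s^{-1})}{1-z},\qquad d_j=c_j-t_j\quad(1\le j\le7).$$
Define affine maps of $R$ by
$$f_0(x)=d_1+s(x-c_1),$$
$$f_j(x)=d_j+\frac{X_{j+1}}{X_j}(x-c_j)\quad(1\le j\le6),$$
$$f_7(x)=c_1+s^2(x-zc_1).$$
For $0\le j\le7$, *cell $j$* is the set of $x$ with $c_{j+1}\preceq x\preceq c_j$.

Let $\Sigma=c_1-c_7$, which is the sum in (1). Equation (1) gives
$$c_0=t_7+1-(z+s^{-1})(1+t_7)=1-\frac1{s(1-z)}.\tag{3}$$
It also gives $s^2(c_7-zc_1)=s^2z(1-\Sigma)=c_0-c_1$. Next, for $1\le j\le6$ we have $d_j=c_{j+1}+t_jt_{j+1}$ and $f_j(c_{j+1})=d_j-(1+t_j)t_{j+1}$. Therefore
$$f_7(c_7)=c_0,\qquad f_j(c_{j+1})=d_{j+1}\quad(1\le j\le6).\tag{4}$$
The points are ordered as follows:
$$0=d_7\prec zc_0\prec z\prec c_7\prec d_6\prec c_6\prec\dots\prec d_1\prec c_1\prec c_1+zs\prec c_0\prec1.\tag{5}$$
Here $c_0\prec1$ follows from (3), and $c_0-c_1\succ X_1/s=zs$.

To *run* a word over $\{0,\dots,7\}$ is to apply the maps $f_j$ for its letters, from left to right. Put
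$$W_0=7\;0\;(1\,2\cdots6),$$
$$W_i=7\;(1\,2\cdots i)\;(i\;\,i{+}1\cdots6)\qquad(1\le i\le6),$$
$$W_7=7\;(1\,2\cdots6)\;7\;0\;0\;(1\,2\cdots6).$$
For example, $W_3=7\,1\,2\,3\,3\,4\,5\,6$.

**Lemma 5 (self-similarity).** Let $0\le i\le7$.

(a) For every $x\in R$, running $W_i$ takes $zx$ to $zf_i(x)$.

(b) If $x$ lies in cell $i$, then each $f_j$ in this run is applied to a point of cell $j$. Each of these points, except possibly the first, is $\succ zc_0$.

*Proof.* (a) For $1\le j\le7$ put
$$U_j(x)=c_j+X_j(x-c_j),\qquad V_j(y)=d_j+X_j(y-d_j)=U_j(y-1).$$
Then $f_7(zx)=U_1(x)$, $U_7(x)=z(1+x)$ and $V_7(y)=zy$.

For $1\le j\le6$, both $f_jU_j$ and $V_jf_j$ equal $x\mapsto d_j+X_{j+1}(x-c_j)$. This map sends $c_{j+1}$ to $d_j-t_jt_{j+1}=c_{j+1}$, so it is $U_{j+1}$. Hence
$$f_jU_j=V_jf_j=U_{j+1},\qquad f_jV_j=V_{j+1}.\tag{6}$$
Also $f_0U_1=V_1f_0$, since both equal $x\mapsto d_1+sX_1(x-c_1)$.

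Using $(1-z)(c_0-c_1)=t_1(z+s^{-1})$, we get for every $y$
$$f_0\big(c_0+z(y-c_0)\big)=d_1+t_1(zs+1)+zs(y-c_1)=c_1+zs(y-d_1).\tag{7}$$
Applying $f_0$ once more gives $d_1+zs^2(y-d_1)=V_1(y)$.

Now put $y=f_i(x)$. For $i=0$ the run is
$$zx\xrightarrow{7}U_1x\xrightarrow{0}V_1y\xrightarrow{1}\cdots\xrightarrow{6}V_7y=zy.$$
For $1\le i\le6$ it is
$$zx\xrightarrow{7}U_1x\xrightarrow{1}\cdots\xrightarrow{i}U_{i+1}x=V_iy\xrightarrow{i}\cdots\xrightarrow{6}V_7y=zy.$$
For $i=7$, using $f_7(c_7)=c_0$, it is
$$zx\xrightarrow{7}U_1x\xrightarrow{1}\cdots\xrightarrow{6}U_7x\xrightarrow{7}c_0+z(y-c_0)\xrightarrow{0}c_1+zs(y-d_1)\xrightarrow{0}V_1y\xrightarrow{1}\cdots\xrightarrow{6}zy.$$

(b) The first point satisfies $0\preceq zx\preceq zc_0\prec c_7$.

Let $1\le j\le6$. By (4) and (6), $V_j(d_{j+1})=c_{j+1}$. Thus $U_j$ sends $d_{j+1}-1\prec0$ to $c_{j+1}$, and it fixes $c_j$. Consequently:

- If $0\preceq x\preceq c_j$, then $U_jx$ lies in cell $j$.
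- If $d_{j+1}\preceq y\prec1$, then $V_jy$ lies in cell $j$.

For $1\le i\le6$ we have $d_{i+1}\preceq y\preceq d_i$, so these two facts cover all remaining points.

For $i=0$, we have $c_1\preceq U_1x\preceq U_1c_0\prec c_0$. By (7) with $y=c_0$, and by (5),
$$f_0(c_0)=c_1+zs(c_0-d_1)\prec c_1+zs\prec c_0.\tag{8}$$
So $d_1\preceq y\prec1$, which handles the points $V_jy$.

For $i=7$, we have $z\preceq U_7x\preceq c_7$. This point therefore lies in cell $7$ and is $\succ zc_0$. The next point lies between $f_7(z)=U_1(1)\succ c_1$ and $f_7(c_7)=c_0$, so it is in cell $0$. Furthermore,
$$d_1\prec V_1(1)=U_1(0)=f_7(0)\preceq y\preceq c_0\prec1 .$$
By (5) this puts $c_1+zs(y-d_1)$ in cell $0$. The two facts above cover the other points.

Finally, every point of cells $0,\dots,6$ is $\succ zc_0$. ∎

We also need one periodic orbit. Let $W_*=3\,4\,5\,6\,7\,0\,1\,2$.

**Lemma 6.** Running $W_*$ is the map $T(x)=\eta+s(x-\eta)$, for a point $\eta\in\mathbb Q^2$ with $\eta''\ne c_3''$. In the run from $\eta$, each $f_j$ is applied to a point $x$ with $c_{j+1}\prec x\prec c_j$ and $x\succ zc_0$.

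*Proof.* The fixed point of $f_0$ is $\omega=c_1+t_1/(s-1)$. By (8) and $s\succ1$, we have $\omega\succ c_0$. Since $\lambda<1/49$, we have $t_1'<\frac13$. Hence, by (3),
$$\omega'-c_1'<\tfrac2{15}<\tfrac27<1-c_0',$$
so $\omega\prec1$.

The run of $W_0$ from $z\omega$, computed in Lemma 5(a), is a cycle:
$$z\omega\xrightarrow{7}U_1\omega\xrightarrow{0}V_1\omega\xrightarrow{1}\cdots\xrightarrow{6}z\omega .$$
Its points satisfy the required strict inequalities:

- $zc_0\prec z\omega\prec z\prec c_7$.
- $c_1\prec U_1\omega=f_7(z\omega)\prec f_7(c_7)=c_0$.
- $c_{j+1}\prec V_j\omega\prec c_j$ for $1\le j\le 6$, because $d_{j+1}\prec\omega\prec1$.

The word $W_*$ is a cyclic shift of $W_0$, so it fixes $\eta=V_3\omega$. Its slope is $s^2\cdot s\cdot X_7/X_1=s$. Finally,
$$\eta-c_3=X_3(\omega-c_3-1),$$
and the second coordinate of this is nonzero by (2). ∎

## 4. From infinitely many pieces to finitely many

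For $x\in R$ and an integer $k$, called the *level*, define the real number
$$x[k]=x'\lambda^k+x''(-\lambda/2)^k .$$
This is linear in $x$, and $(zx)[k]=x[k+1]$. If $x\prec y$, then $x[k]<y[k]$ for all large $k$.

The slope of $f_i$ has the form $a_iz^{-\sigma_i}$ with $a_i$ a positive rational:
$$(a_0,\sigma_0)=(S,-2),\qquad (a_7,\sigma_7)=(S^2,-4),$$
$$(a_j,\sigma_j)=(p_{j+1}/p_j,\;e_j-e_{j+1})\quad(1\le j\le6).$$
Define increasing rational affine maps of the real line by
$$f_{i,k}(\xi)=a_i\xi+f_i(0)[k+\sigma_i].$$
They satisfy
$$f_{i,k}(x[k])=f_i(x)[k+\sigma_i]\qquad(x\in R).\tag{9}$$

To *run a word $j_1j_2\cdots$ from level $\ell_1$* is to apply $f_{j_1,\ell_1},f_{j_2,\ell_2},\dots$, where $\ell_{m+1}=\ell_m+\sigma_{j_m}$. By (9), the run from $x[\ell_1]$ is the run from $x$ in $R$, with each point evaluated at the current level.

Define open intervals $I_{i,k}=(c_{i+1}[k],\,c_i[k])$, and put
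$$J_{i,k}=I_{i,k}\quad(i\le6),\qquad J_{7,k}=(c_0[k+1],\,c_7[k]).$$
By (5), for all large $k$,
$$0<c_0[k+1]<c_7[k]<\dots<c_1[k]<c_0[k].\tag{10}$$
Thus the intervals $J_{i,k}$ with $k$ large are pairwise disjoint, and $I_{7,k}$ contains all intervals of higher level. The *rank* of $f_{i,k}$ is $\max(k,k+\sigma_i)$.

**Lemma 7.** The following holds for all large $k$, all $i$ and all $\xi\in I_{i,k}$.

(a) Running $W_i$ from level $k-1$ takes $\xi$ to $f_{i,k}(\xi)$.

(b) Every map used has smaller rank than $f_{i,k}$.

(c) The first map $f_{7,k-1}$ is applied to a point of $I_{7,k-1}$. Every later map $f_{j,\ell}$ is applied to a point of $J_{j,\ell}$.

*Proof.* Put $k^+=k+\sigma_i$. The successive levels of the run, including the final one, are:

- for $i=0$: $\;k-1,\ k-5,\ k-7=k^+-e_1,\ \dots,\ k^+-e_7$;
- for $1\le i\le6$: $\;k-1,\ k-e_1,\ \dots,\ k-e_{i+1}=k^+-e_i,\ \dots,\ k^+-e_7$;
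- for $i=7$: $\;k-1,\ k-e_1,\ \dots,\ k-e_7,\ k-5,\ k-7,\ k-9=k^+-e_1,\ \dots,\ k^+-e_7$.

All are smaller than $\max(k,k^+)$, which proves (b). The final level is $k^+-1$.

Write $\xi=x[k]=(zx)[k-1]$ for some $x\in R$. By Lemma 5(a), the run ends at
$$(zf_i(x))[k^+-1]=f_i(x)[k^+]=f_{i,k}(\xi).$$
This proves (a).

For (c), apply Lemma 5(b) to $x=c_{i+1}$ and $x=c_i$. This gives finitely many relations in $R$, each of which is an equality or a relation $\prec$. They are evaluated at levels within a fixed distance of $k$. So for large $k$, the runs from both endpoints of $I_{i,k}$ stay in the closures of the required intervals. All the maps are strictly increasing, so the run from $\xi$ stays in the open intervals. ∎

### Choice of constants

Let $\theta=(\eta',c_3'')$. By Lemma 6 there are rationals $\gamma>0$ and $\delta\ne0$ with
$$\theta=c_3-(\gamma,0)=\eta+(0,\delta).$$
Since $X_3'=\alpha$ and $s''=\beta$,
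$$U_3^m(\theta)=c_3-(\gamma\alpha^m,0),\qquad T^m(\theta)=\eta+(0,\delta\beta^m).\tag{11}$$

Consider the infinite run of $W_*W_*W_*\cdots$ from $\theta$ in $R$. Its first coordinates are those of the periodic run from $\eta$. Its second coordinates are bounded, because $\beta<1$. The strict inequalities of Lemma 6 therefore give a single threshold $\ell_0$ with this property:

> **(P)** Whenever $f_j$ is applied to a point $x$ in this infinite run, $x[\ell]\in J_{j,\ell}$ for every $\ell\ge\ell_0$.

Increase $\ell_0$ so that (10) and Lemma 7 hold for all $k\ge\ell_0$. Put
$$M=20\max_i|\sigma_i|,\qquad L=\ell_0+M,\qquad K=L+M,\qquad H=c_0[L].$$
Each word $W_i$ or $W_*$ has at most $16$ letters. So a run of one of these words from a level $\ge K$ stays at levels $\ge L$.

### The map $G$

Define
$$G=f_{i,k}\ \text{ on }J_{i,k}\quad(L\le k<K),\qquad G=f_{i,K}\ \text{ on }I_{i,K},$$
for $0\le i\le7$. By (10), these are finitely many disjoint subintervals of $(0,H)$. All the data are rational.

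**Lemma 8 (simulation).** If $k\ge K$ and $\xi\in I_{i,k}$, then $\xi\leadsto f_{i,k}(\xi)$. If $k>K$, the $G$-orbit of $\xi$ passes through every point of the run in Lemma 7.

*Proof.* We use induction on the rank of $f_{i,k}$, which is at least $K$. For $k=K$ the claim is the definition of $G$.

Let $k>K$ and consider the run in Lemma 7. Its first map $f_{7,k-1}$ has level $\ge K$ and smaller rank, and is applied in $I_{7,k-1}$. So the induction hypothesis covers it.

Each later map $f_{j,\ell}$ has $\ell\ge L$ and is applied in $J_{j,\ell}$. If $\ell<K$, this is one step of $G$. If $\ell\ge K$, the induction hypothesis covers it. ∎

Together with the definition of $G$, this gives
$$\xi\leadsto f_{j,\ell}(\xi)\qquad\text{for all }\ell\ge L\text{ and }\xi\in J_{j,\ell}.\tag{12}$$

## 5. Proof of Theorem 3

Given $h$, take $e=2rh$, and let $G$ and $H$ be as above. Fix $n\ge1$ and put $k=K+ne$. We describe the $G$-orbit of the single point $\theta[k]$ in two ways.

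**The orbit passes through the input.** For $0\le m\le n$ put
$$\chi_m=(U_3^m\theta)[k-me].$$
By (P), $\chi_0=\theta[k]\in I_{3,k}$.

Suppose $m<n$ and $\chi_m\in I_{3,k-me}$. Then $k-me>K$, so by Lemma 8 the orbit follows the run of $W_3$. The first three letters $7\,1\,2$ take a point $x[k-me]$ to $(U_3x)[k-me-e_3]$. Since $e_3=e$, they take $\chi_m$ to $\chi_{m+1}$. The next letter is $3$, so $\chi_{m+1}\in I_{3,k-(m+1)e}$ by Lemma 7(c).

By induction and (11),
$$\theta[k]\leadsto\chi_n=c_3[K]-\gamma\lambda^K\alpha^n .$$
Define $\mathrm{in}(\tau)=c_3[K]-\gamma\lambda^K\tau$, so that $\chi_n=\mathrm{in}(\alpha^n)$.

**The orbit ends at the output.** Run $W_*W_*\cdots$ from $\theta[k]$ at level $k$. By (P) and (12), the $G$-orbit follows each step that starts at a level $\ge L$.

One round of $W_*$ changes the level by $\sigma_0+\dots+\sigma_7=-2$. The first $ne/2$ rounds therefore start above level $K$ and stay at levels $\ge L$. By (11), they end at level $K$, at the point
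$$\eta[K]+\delta(-\lambda/2)^K\beta^{ne/2}.\tag{13}$$

Continue the run until the level first drops below $L$. The letters and levels in this last part do not depend on $n$. So the final point is a fixed increasing rational affine function of (13). Since $\delta\ne0$, it equals $\mathrm{out}(\beta^{ne/2})$ for a non-constant rational affine map $\mathrm{out}$ that is independent of $n$.

The final level $\ell$ satisfies $\ell_0\le\ell<L$. By (P), the final point lies in some $J_{j,\ell}$. It therefore exceeds $c_0[\ell+1]\ge H$, and $G$ is undefined there.

**Conclusion.** The map $G$ is deterministic, so $\theta[k]$ has just one orbit. This orbit contains $\mathrm{in}(\alpha^n)$, and its last point is $\mathrm{out}(\beta^{ne/2})$. Since $\beta^{ne/2}=\beta^{rhn}=\alpha^{hn/6}$, we obtain
$$\mathrm{in}(\alpha^n)\leadsto\mathrm{out}(\alpha^{hn/6})>H.\qquad∎$$

## 6. Proof of Theorem 1

We use two classical theorems.

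- **Minsky [13].** There is a deterministic two-counter machine $\mathcal M$ for which it is undecidable, given $\rho$, whether $\mathcal M$ halts from counter values $(\rho,0)$.
- **Zsigmondy [16].** If $a>b\ge1$ are coprime integers and $N>6$, then some prime divides $a^N-b^N$ and divides no $a^m-b^m$ with $1\le m<N$.

A *register program* has finitely many states and one rational register $\xi$. Each state has finitely many rules of the form

> if $\xi\in I$, set $\xi:=a\xi+b$ and go to state $q$.

Here $a\ne0$ and $b$ are rational. The guards $I$ of a state are disjoint open intervals with rational or infinite endpoints.

**Arithmetic.** We represent counter values $(m_1,m_2)$ by $\xi=\alpha^n$, where $n=2^{m_1}3^{m_2}$. By Theorem 3, the routine
$$\xi:=\mathrm{in}(\xi);\qquad \textbf{while }\xi<H\textbf{ do }\xi:=G(\xi);\qquad \xi:=\mathrm{out}^{-1}(\xi)$$
turns $\alpha^n$ into $\alpha^{hn/6}$. The choices $h=12$ and $h=18$ increment the two counters. The choices $h=3$ and $h=2$ decrement them when they are positive.

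When $\mathcal M$ halts, a fifth routine divides $\xi$ by $\alpha$ as long as $\xi<(1+\alpha)/2$. It ends with $\xi=1$. In all five routines, the register stays in a bounded set independent of $n$.

**Zero tests.** A counter is zero exactly when the corresponding prime does not divide $n$. So it suffices to know $n$ modulo $6$.

Choose a multiple $N>6$ of $6$ that exceeds the denominators of all coefficients in the five routines. Apply Zsigmondy's theorem to $8^{6r}$ and $7^{6r}$. It gives a prime $\pi$ modulo which $\alpha$ is a unit of order exactly $N$. Then $N$ divides $\pi-1$, so $\pi>N$ and every coefficient can be reduced modulo $\pi$.

The program stores $\xi\bmod\pi$ in its finite control and updates it at every step. When $\xi=\alpha^n$, this residue determines $n$ modulo $N$, and hence modulo $6$.

We now have a fixed register program that simulates $\mathcal M$. On input $\rho$, it starts with $\xi=\alpha^{2^\rho}$ and the corresponding residue.

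**Positive slopes.** Keep a sign $\varepsilon=\pm1$ in the control and store $\varepsilon\xi$ in place of $\xi$, reflecting the guards when $\varepsilon=-1$. Flip $\varepsilon$ whenever a rule has negative slope. Every update of the stored value then has positive slope.

After the fifth routine, translate the stored value $\pm1$ to $1$ and enter a single halting state, whose update is the identity.

**Removing the states.** Number the states $0,\dots,Q-1$. Choose a rational $\Lambda$ such that all stored values in these computations lie in $(-\Lambda,\Lambda)$. Encode state $q$ with stored value $\xi$ by
$$\frac1Q\Big(q+\frac{\xi+\Lambda}{2\Lambda}\Big)\in(0,1).$$

Restrict each rule to the open interval on which its guard holds and both the old and new values lie in $(-\Lambda,\Lambda)$. Under the encoding, the rules become increasing rational affine maps on finitely many disjoint open intervals. Extend each one to its left endpoint, and let $F$ be the identity elsewhere. Then $F$ is a PAM. It follows the computations step by step, always in the interior of a piece.

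Let $\xi_\rho$ encode the initial configuration, and let $\zeta$ encode the halting state with value $1$. The orbit of $\xi_\rho$ contains $\zeta$ exactly when $\mathcal M$ halts on $\rho$. This is also exactly when the orbit enters the open interval encoding the halting state. ∎

## 7. Proof of Corollary 2

We use rational rates and constants. Multiplying the variables by a common denominator makes them integers, as in [6], without changing durations. All invariants are trivial, and all variables start at zero. Let $F$, $\zeta$ and $\xi_\rho$ be as in Theorem 1.

**Part 1.** Represent $\xi$ by $(x,y)=(\xi,0)$ in a main location with rates $(1,1)$. For each piece $I$ of $F$, with formula $a\xi+b$, add an edge guarded by $x\in I\wedge y=0$. This edge can only be taken before any time elapses. It leads through two locations:

1. The first has rates $(1,a)$. It is left when $x=1$, resetting $x$. Now $y=a(1-\xi)$.
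2. The second has rates $(1,1)$. It is left when $y=a+b$, resetting $y$. This takes time $a\xi+b\ge0$.

The automaton then returns to the main location with $(x,y)=(F(\xi),0)$.

The initial location has rates $(1,1)$ and is left when $y=\xi_\rho$, resetting $y$. An edge from the main location, guarded by $x=\zeta\wedge y=0$, leads to the goal. The goal is reachable exactly when the orbit of $\xi_\rho$ contains $\zeta$. All rates are positive, and $x$ is a clock.

**Part 2.** As in [6], we shrink the encoding at every step. Represent $\xi$ at scale $\tau>0$ by $(x,u,y)=(\tau\xi,\tau,0)$, in a main location with all rates zero.

For each piece $[l,l')$ of $F$, with formula $a\xi+b$, add a cycle through six locations:

| Rates of $(x,u,y)$ | Exit guard | Values on exit |
|---|---|---|
| $(-l,\,-1,\,1)$ | $u=0\wedge x\ge0$ | $(\tau(\xi-l),\,0,\,\tau)$ |
| $(l-l',\,1,\,-1)$ | $y=0\wedge x<0$ | $(\tau(\xi-l'),\,\tau,\,0)$ |
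| $(1,\,0,\,1)$ | $x=0$ | $(0,\,\tau,\,\tau(l'-\xi))$ |
| $(-a/2,\,0,\,-1)$ | $y=0$ | $(a\tau(\xi-l')/2,\,\tau,\,0)$ |
| $((al'+b)/2,\,-1,\,1/2)$ | $u=0$ | $(\tau F(\xi)/2,\,0,\,\tau/2)$ |
| $(0,\,1,\,-1)$ | $y=0$ | $(\tau F(\xi)/2,\,\tau/2,\,0)$ |

The cycle can be completed exactly when $\xi\in[l,l')$. It takes time at most $6\tau$ and produces $F(\xi)$ at scale $\tau/2$.

The initial location has rates $(\xi_\rho,1,0)$ and exit guard $u=1$. The goal is reached from the main location through a location with rates $(-\zeta,-1,0)$ and exit guard $u=0\wedge x=0$.

Again the goal is reachable exactly when the orbit of $\xi_\rho$ contains $\zeta$. In that case it is reachable within time $1+6\sum_{m\ge0}2^{-m}+1=14$. ∎

## 8. What remains open

The map $F$ has very many pieces, and Theorem 1 does not settle the two-piece problem of [5, 8]. Nor does it cover injective or continuous maps. The continuous case may need a different idea, since continuous piecewise affine interval maps with nonzero slopes are never infinitely renormalizable [12]. Corollary 2 leaves open time-bounded reachability with two variables and rates of both signs.
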